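\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theor}{Theorem}[section]
\newtheorem{prop}[theor]{Proposition}
\newtheorem{lemma}[theor]{Lemma}
\newtheorem{cor}[theor]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[theor]{Definition}
\newtheorem{hypothese}[theor]{Hypothesis}
\newtheorem{rema}[theor]{Remark}

\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\cO}{\mathcal O}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cW}{\mathcal W}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fn}{\mathfrak n}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fX}{\mathfrak X}
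\newcommand{\la}{\mathrm{la}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\GL}{\mathrm{GL}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Kos}{Kos}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\ad}{ad}

\begin{document}

\title{Multiplicities of $p$-adic eigenforms of infinite slope}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Consider a definite unitary group in $n\geq3$ variables which is split at the places above $p$. We prove that every classical system of Hecke eigenvalues whose Galois representation is irreducible over the cyclotomic tower also belongs to a non-classical overconvergent eigenform of the same weight. There is no condition on the local component at $p$ and none on the residual representation. The overconvergent multiplicity exceeds the classical one by a factor which grows at least exponentially in $n^2$. The main tool is a coherent sheaf of overconvergent forms of infinite slope on the spectrum of the big Hecke algebra.
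\end{abstract}

\tableofcontents

\section{Introduction}

Is an overconvergent $p$-adic eigenform of dominant algebraic weight classical as soon as its Galois representation is de Rham at $p$? This is Question A of Hellmann, Hernandez and Schraen \cite{HHS}. For modular curves and irreducible Galois representations the answer is yes, whatever the slope \cite{Pan2,Jia}. We show that for definite unitary groups in at least three variables the answer is no at \emph{every} classical point, under an irreducibility assumption.

In higher rank the question has mostly been studied for forms of finite slope. Under Taylor--Wiles hypotheses, a generic crystalline eigensystem of finite slope and dominant weight contains a classical form \cite{BHS}. For $n=3$ it is proved in \cite{HHS} that such an eigensystem also contains non-classical forms exactly when its refinement is very critical at some embedding. These are called \emph{undercover} forms there. When $p$ is totally split, this condition forces a local Galois representation to be a sum of characters, and the examples of \cite{HHS} are induced from Hecke characters. So undercover forms of finite slope are exceptional. The closest known phenomenon at general crystalline points is due to Ding \cite{Din} and Breuil--Ding \cite{BD}, who find extra locally algebraic constituents in Hecke eigenspaces. All these works use refinements and eigenvarieties, which are not available at a supercuspidal point.

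We now state the results. Let $E/F$ be a CM extension of a totally real field in which all places above $p$ split. Let $U$ be a unitary group in $n\geq 2$ variables for $E/F$, compact at infinity and viewed as a group over $\QQ$. Thus $G=U(\QQ_p)=\prod_{v|p}\GL_n(F_v)$. Let $B=TN$ be the upper triangular Borel subgroup and $W$ the absolute Weyl group. Fix a tame level $K^p$ and a large finite extension $L/\QQ_p$. Let $\Pi$ be the Banach space of continuous $L$-valued functions on $U(\QQ)\backslash U(\mathbb A^\infty)/K^p$.

As in \cite[\S5.1]{HHS}, the space $S^\dagger_\kappa(K^p)$ of overconvergent forms of weight $\kappa\in\ft^*$ is the $\kappa$-eigenspace of $\ft$ in $(\Pi^{\la})^{\fn}$. The subspace $S^{\cl}_\kappa(K^p)$ of classical forms consists of the vectors which are finite under a compact open subgroup of $G$. These spaces carry an action of the algebra $\TT^S$ of spherical Hecke operators at the split places outside a finite set $S$. For a character $\chi:\TT^S\to L$ occurring in $\Pi$, let $\rho_\chi$ be the associated representation of $\Gal_E$.

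\begin{theor}\label{thm:intro1}
Assume $n\geq3$. Let $\lambda$ be a dominant algebraic weight and let $\chi:\TT^S\to L$ be a character with $S^{\cl}_\lambda(K^p)[\chi]\neq0$. Assume that the restriction of $\rho_\chi$ to $\Gal_{E(\zeta_{p^\infty})}$ is absolutely irreducible. Then, after enlarging $L$, the space $S^\dagger_\lambda(K^p)[\chi]$ contains a non-classical form which is also an eigenform, of infinite slope, for the Atkin--Lehner ring.
\end{theor}

The prime $p$ is arbitrary and may ramify in $F$. The irreducibility assumption follows from the Taylor--Wiles hypothesis of \cite{HHS}, but it also allows a trivial residual representation.

The space $S^{\cl}_\lambda(K^p)[\chi]$ is infinite dimensional. To compare multiplicities we fix a radius of analyticity and an eigenvalue of a unipotent element. Let $H\subset G$ be a uniform open subgroup with an ordered basis $h_1,\dots,h_d$, where $h_1$ lies in the center of $N$. For $s\geq1$ put $L_s=L(\zeta_{p^{s+1}})$. Let $S^\dagger_{\kappa,s}$ be the space of $f\in S^\dagger_\kappa(K^p)\otimes_LL_s$ such that
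\begin{equation}\label{eq:def}
h_1^{p^s}f=\zeta_pf\qquad\text{and}\qquad
\bigl\|(h_1-1)^{\alpha_1}\cdots(h_d-1)^{\alpha_d}f\bigr\|=O\bigl(|\zeta_{p^{s+1}}-1|^{|\alpha|}\bigr).
\end{equation}
Let $S^{\cl}_{\kappa,s}$ be its subspace of classical forms.

\begin{theor}\label{thm:intro2}
Let $\lambda$ and $\chi$ be as in Theorem \ref{thm:intro1}. One can choose $H$ and its basis such that the following holds for all large even $s$.
\begin{enumerate}[1)]
\item The space $S^\dagger_{w\cdot\lambda,s}[\chi]$ has a finite dimension $m^\dagger$ which is independent of $w\in W$.
\item The integer $m^{\cl}=\dim S^{\cl}_{\lambda,s}[\chi]$ is positive and
\[ m^\dagger\ \geq\ \Bigl(\frac{2^{n(n-1)/2}}{n!}\Bigr)^{[F:\QQ]}\,m^{\cl}. \]
If $n=3$ and $F=\QQ$, then $m^\dagger\geq2m^{\cl}$.
\end{enumerate}
\end{theor}

Both theorems come from a substitute for the eigenvariety in infinite slope. Let $\TT$ be a local factor of the big Hecke algebra acting on $\Pi$ and let $\fX=(\Spf\TT)^{\rm rig}$. The Sen polynomials define a map $\fX\to\Spec Z(\fg)$. The points of $\widetilde\fX=\fX\times_{\Spec Z(\fg)}\ft^*$ are eigensystems together with an ordering of their Sen weights. Put $b=[F:\QQ]\,n(n+1)/2$.

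\begin{theor}\label{thm:intro3}
Let $\mathcal U\subset\fX$ be a quasi-compact open subset. After enlarging $L$, one can choose $H$ and its basis such that for all large $s$ there is a coherent sheaf $\cW$ on the preimage of $\mathcal U$ in $\widetilde\fX_{L_s}$ with the following properties.
\begin{enumerate}[1)]
\item The fiber of $\cW$ at any point $(x,\kappa)$ is dual to $S^\dagger_{\kappa,s}[\fm_x]$.
\item If $\dim_x\fX\leq b$, then the stalk of $\cW$ at $(x,\kappa)$ is zero or Cohen--Macaulay of dimension $b$.
\end{enumerate}
\end{theor}

The integer $m^\dagger$ is the rank of $\cW$. It is therefore also the multiplicity at the nearby points of $\fX$, most of which are not classical (Corollary \ref{cor:constant}). For modular curves, the relation between overconvergent forms, highest weight vectors and Sen weights is due to Howe \cite{How} and Pan \cite{Pan1}. Our construction uses no Shimura variety and no patching. It applies to any quasi-split group, see Theorems \ref{thm:coherence} and \ref{thm:main}.

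Here is why undercover forms have to exist. The sheaf $\cW$ is one value of a functor on highest weight modules, which is an infinite slope counterpart of the patching functor of \cite{HHS}. Near a classical point, this functor sends Verma modules to vector bundles on a fiber of the Sen map. That fiber has dimension $\nu=\dim\fn$. The BGG resolution of $L(\lambda)$ becomes a free resolution of $m^{\cl}$ copies of the residue field. Such a resolution has total rank at least $2^\nu m^{\cl}$, whereas there are only $|W|$ Verma modules. For $n\geq3$ we have $2^\nu>|W|$.

The difficulty is the coherence of $\cW$, because no compact Hecke operator at $p$ is available. We use the infinitesimal character instead, which is given by functions on $\fX$ by \cite{DPS,PQ}. For radii close to $1$, the reduction of a completed Iwasawa module is a graded module; results of this kind go back to \cite{ST,AW}. Sorgdrager \cite{Sor} used this to extract several relations from a single Casimir element, and so bounded Gelfand--Kirillov dimensions for $\GL_2$. We apply his idea to a subgroup $H$ which is stretched along a regular nilpotent element $\xi\in\fg^*$. The relations we obtain are the Mishchenko--Fomenko polynomials of $\xi$ \cite{MF}, to any prescribed $p$-adic precision. For generic $\xi$ they have no non-trivial common zero on $\fn^\perp$, and this gives finiteness. A second ingredient is a bound on the dimension of supports, proved with an auxiliary polynomial. It shows that the $|W|$ vector bundles above have the same rank.

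\begin{rema}
We do not determine $m^\dagger/m^{\cl}$. The B\'ezout number of the Mishchenko--Fomenko polynomials, divided by $|W|$, suggests the value $(1!\,2!\cdots(n-1)!)^{[F:\QQ]}$. This is only a guess.
\end{rema}

Section \ref{sec:cone} contains the geometric statement on the nilpotent cone. Section \ref{sec:dist} derives the relations satisfied by Iwasawa modules with an infinitesimal character. In section \ref{sec:sheaves} we construct the sheaves and bound their supports. Section \ref{sec:main} treats multiplicities at classical points, and section \ref{sec:unitary} specializes to unitary groups.

\subsection*{Notations}

Until section \ref{sec:unitary}, $\underline G$ is a quasi-split connected reductive group over $\QQ_p$ which is not a torus, and $G=\underline G(\QQ_p)$. We fix a Borel subgroup $B=TN$ and write $\fg,\mathfrak b,\ft,\fn$ for the Lie algebras over $\QQ_p$. We put
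\[ d=\dim\fg,\qquad \nu=\dim\fn,\qquad b=\dim\mathfrak b=d-\nu. \]
The field $L$ is a finite extension of $\QQ_p$ splitting $\underline G$, with ring of integers $\cO_L$, uniformizer $\pi_L$ and residue field $k_L$. Weights and $\fg$-modules have coefficients in $L$ or in a finite extension. We write $Z(\fg)$ for the center of $U(\fg)$, $\delta_G$ for the half sum of the positive roots, and $w\cdot\kappa=w(\kappa+\delta_G)-\delta_G$. The Verma module of highest weight $\kappa$ is $M(\kappa)$ and its simple quotient is $L(\kappa)$. We fix a compatible system $(\zeta_{p^i})$ of primitive roots of unity. Koszul complexes are denoted by $\Kos$ and placed in non-negative homological degrees.

\section{Lines in the nilpotent cone}\label{sec:cone}

Fix a finite set $\mathcal P$ of homogeneous generators of positive degree of the algebra of invariant polynomials on $\fg^*$. Their zero locus is the nilpotent cone $\cN$. Let $\cN_{\rm reg}$ be its regular locus.

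\subsection{A transversality property}

\begin{defin}
An element $\xi\in\cN_{\rm reg}$ is \emph{transverse} if there is no non-zero $\eta\in\fn^\perp\otimes\overline\QQ_p$ such that $t_1\xi+t_2\eta\in\cN$ for all $t_1,t_2\in\overline\QQ_p$.
\end{defin}

\begin{prop}\label{prop:transverse}
The transverse elements form a dense open subset of $\cN_{\rm reg}$.
\end{prop}

\begin{proof}
We work over $\overline\QQ_p$. The pairs $(\xi,[\eta])$ whose span lies in $\cN$ form a closed subset of $\cN_{\rm reg}\times\mathbb P(\fn^\perp)$. So the transverse locus is open. Suppose that it is empty. Then there are a smooth connected variety $Y$, an \'etale map $\xi:Y\to\cN_{\rm reg}$ and a map $\eta:Y\to\fn^\perp\smallsetminus\{0\}$ such that
\[ \Phi:Y\times\mathbb A^2\longrightarrow\fg^*,\qquad(y,t_1,t_2)\longmapsto t_1\xi(y)+t_2\eta(y) \]
takes values in $\cN$.

Let $\mu:T^*(\underline G/\underline B)\to\cN$ be the Springer resolution and $\theta$ the Liouville form. The map $\mu$ is proper and is an isomorphism over $\cN_{\rm reg}$. Hence $\Phi$ has a unique rational lift $\widetilde\Phi$, which is defined outside a closed subset of codimension at least $2$. The form $\widetilde\Phi^*\theta$ therefore extends to $Y\times\mathbb A^2$. It has weight one for the scaling of $(t_1,t_2)$, so that
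\[ \widetilde\Phi^*\theta=t_1\theta_1+t_2\theta_2+f_1\,dt_1+f_2\,dt_2,\qquad\theta_i\in\Omega^1(Y),\quad f_i\in\cO(Y). \]
The set $\mu^{-1}(\fn^\perp)$ is the union of the conormal bundles of the Schubert cells, and $\theta$ vanishes on each of them. The generic point of the divisor $t_1=0$ is mapped into this set. Hence $\theta_2=0$ and $f_2=0$.

On the divisor $t_1=1$ the form $\widetilde\Phi^*d\theta$ is thus pulled back from $Y$. Evaluate it at $t_2=0$. We find that $\eta(y)=d\Phi(\partial/\partial t_2)$ is orthogonal to $d\xi(T_yY)$ for the symplectic form of $\cN_{\rm reg}$. Since $\xi$ is \'etale, this gives $\eta(y)=0$, a contradiction.
\end{proof}

\subsection{Mishchenko--Fomenko polynomials}\label{sec:coord}

Let $e_1$ be a non-zero element of the center of $\fn$. Every regular nilpotent $G$-orbit in $\fg^*$ is Zariski dense in $\cN$. It therefore contains a transverse element $\xi$ with $\xi(e_1)\neq0$. Fix such a $\xi$ and rescale $e_1$ so that $\xi(e_1)=1$. Choose a basis $e_2,\dots,e_d$ of $\ker\xi$ such that $e_1,\dots,e_\nu$ is a basis of $\fn$. An element $P\in\mathcal P$ of degree $q$ can be written
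\begin{equation}\label{eq:MF}
P=\sum_{i=1}^{q}e_1^{q-i}P_i(e_2,\dots,e_d)
\end{equation}
with $P_i$ homogeneous of degree $i$. There is no term $i=0$ because $P(\xi)=0$. We rescale $P$ so that the $P_i$ have coefficients in $\ZZ_p$.

\begin{cor}\label{cor:null}
There is an integer $c\geq1$ such that the ideal of $\ZZ_p[e_2,\dots,e_d]$ generated by $e_2,\dots,e_\nu$ and all the $P_i$ contains $p^ce_l^c$ for every $l>\nu$.
\end{cor}

\begin{proof}
A common zero of the generators is an element $\eta\in\fn^\perp\otimes\overline\QQ_p$ with $P_i(\eta)=0$ for all $P$ and $i$. Then $P(t_1\xi+t_2\eta)=\sum_it_1^{q-i}t_2^iP_i(\eta)=0$ for all $P$, so $\eta=0$. Now apply the Nullstellensatz.
\end{proof}

\section{Iwasawa modules with an infinitesimal character}\label{sec:dist}

\subsection{Distribution algebras}\label{sec:H}

Let $j\geq1$ be an integer and put $j'=j(q_0+1)$, where $q_0$ is the largest degree of an element of $\mathcal P$. For an integer $k$ set
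\[ x_1=p^{k+j}e_1,\qquad x_i=p^ke_i\quad(i\geq2),\qquad\cL=\bigoplus_{i=1}^d\ZZ_px_i. \]
We always take $k$ so large that $[\cL,\cL]\subset p^{j'+1}\cL$ and that $H=\exp(\cL)$ is a uniform open subgroup of $G$. It has the ordered basis $h_i=\exp(x_i)$. Recall that $H^{p^i}=\exp(p^i\cL)$, and that the cosets of $H^{p^i}$ correspond under $\exp$ to the cosets of $p^i\cL$ \cite[Ch.~4 and 9]{DDMS}.

Fix an integer $g\geq0$ and put
\[ \Lambda=\cO_L[[H]][[u_1,\dots,u_g]]=\cO_L[[H\times\ZZ_p^g]]. \]
For $s\geq1$ let $L_s=L(\zeta_{p^{s+1}})$, with ring of integers $\cO_s$, uniformizer $\pi_s$ and residue field $k_s$. Put $\varpi_s=\zeta_{p^{s+1}}-1$ and $r_s=|\varpi_s|$. Then $1/p<r_s<1$ and $r_s\to1$. We use the Banach algebras of \cite[\S4]{ST},
\[ A_s=D_{r_s}(H,L_s),\qquad R_s=L_s\langle u_1/\varpi_s,\dots,u_g/\varpi_s\rangle,\qquad D_s=A_s\widehat\otimes R_s=D_{r_s}(H\times\ZZ_p^g,L_s). \]
They are normalized so that the ordered monomials in the $(h_i-1)/\varpi_s$ and the $u_i/\varpi_s$ form an orthonormal basis. They are noetherian, and $D_s$ is flat over $\Lambda[1/p]$. We denote unit balls by a superscript $\circ$. The ring $D_s^\circ/\pi_s$ is a commutative polynomial ring over $R_s^\circ/\pi_s$ in the images $X_i$ of the $(h_i-1)/\varpi_s$. In particular $D_s^\circ$ is noetherian. The Lie algebra $\fg$ embeds in $A_s$ by $x_i=\log h_i$. We put
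\[ h=h_1^{p^s},\qquad\gamma=\frac{h-\zeta_p}{\zeta_p-1},\qquad y_i=\frac{p^sx_i}{\zeta_p-1}. \]

\begin{lemma}\label{lem:symbols}
\begin{enumerate}[(i)]
\item The elements $\gamma$ and $y_i$ lie in $A_s^\circ$. Their reductions are $X_1^{p^s}-1$ and $X_i^{p^s}-X_i^{p^{s+1}}$. Moreover $y_1=v\gamma$, where $v\in\cO_s\langle\gamma\rangle$ has a unit as constant term.
\item The elements $\gamma$ and $y_i$ are central in $D_s^\circ/p^{j'}$.
\item The left module $\cQ^\circ=D_s^\circ/(D_s^\circ\gamma+\sum_{i=2}^\nu D_s^\circ y_i)$ has no $p$-torsion.
\item The ring $\overline\cQ=\cQ^\circ/p^j$ is the quotient of $D_s^\circ/p^j$ by the central regular sequence $\gamma,y_2,\dots,y_\nu$. It is finite free over the polynomial ring $\cB=(R_s^\circ/p^j)[y_{\nu+1},\dots,y_d]$ in $b$ variables.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Put $\gamma_i=(h_i^{p^s}-1)/(\zeta_p-1)$, so that $\gamma=\gamma_1-1$. We have $r_s^{p^s}=|\zeta_p-1|>r_s/p$. The binomial formula, applied to $h_i$ and to $\zeta_{p^{s+1}}$, then shows that $\gamma_i$ lies in $A_s^\circ$ and reduces to $X_i^{p^s}$. Next,
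\[ y_i=\sum_{l\geq1}(-1)^{l-1}\frac{(\zeta_p-1)^{l-1}}{l}\,\gamma_i^l . \]
The coefficients are integral and tend to $0$, and the series reduces to $\gamma_i-\gamma_i^p$. Finally $\log\zeta_p=0$, so $(\zeta_p-1)y_1=\log(1+(\zeta_p-1)\zeta_p^{-1}\gamma)$. This gives $v$, with constant term $\zeta_p^{-1}$.

(ii) It suffices to treat the $\gamma_i$. Every $h'\in H$ satisfies $\|h'-1\|\leq r_s$. The binomial formula gives $\|h'^{p^{s+l}}-1\|\leq p^{-l}|\zeta_p-1|$ for $l\geq0$. The commutator of $h_i^{p^s}$ and $h_l$ lies in $H^{p^{s+j'+1}}$, because $[\cL,\cL]\subset p^{j'+1}\cL$. Therefore
\[ \|[\gamma_i,(h_l-1)/\varpi_s]\|\leq p^{-j'-1}r_s^{-1}\leq p^{-j'}. \]

(iii) Write $z_1=\gamma$ and $z_i=y_i$ for $2\leq i\leq\nu$, and let $I$ be the left ideal they generate. We have $[z_i,z_l]\in pI$, because $x_1$ is central in $\fn$, $\fn$ is a subalgebra, and $y_1\in I$. Suppose $\sum a_iz_i\in\pi_sD_s^\circ$. By (i) the reductions of the $z_i$ form a regular sequence. Hence $a_i\equiv\sum_la_{il}z_l$ modulo $\pi_s$ for an alternating matrix $(a_{il})$. It follows that
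\[ \sum a_iz_i\in\sum_{i<l}a_{il}[z_l,z_i]+\pi_sI\subset\pi_sI. \]
So $I\cap\pi_sD_s^\circ=\pi_sI$.

(iv) Both statements hold modulo $\pi_s$ by (i). They lift by flatness over $\cO_s/p^j$.
\end{proof}

We shall also use the $\cO_s$-algebra $U^\circ\subset U(\fg)\otimes L_s$ generated by the $y_i$, with its filtration $U^\circ_{\leq i}$ by the degree.

\begin{lemma}\label{lem:U}
The algebra $A_s$ is flat over $U(\fg)$. For $x\in\cL$, the element $\exp(p^{s+1}x)$ of $H$ is the sum in $A_s$ of the exponential series. Moreover $\cO_L[[H^{p^{s+1}}]]\subset U^\circ_{\leq i}+p^iA_s^\circ$ for all $i\geq0$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:symbols}(i), $A_s^\circ$ is finite free over the $p$-adic completion of the noetherian ring $U^\circ$. This gives flatness. We have $p^{s+1}x\in p(\zeta_p-1)U^\circ_{\leq1}$. So the $l$-th term of the exponential series lies in $p^lU^\circ_{\leq l}$, and the series converges to the group element whose logarithm is $p^{s+1}x$. The last assertion follows by continuity.
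\end{proof}

\subsection{Lattices}

The next lemma is a version of the comparison results of \cite{AW} and \cite{Sor}. We need it at the level of resolutions.

\begin{lemma}\label{lem:lattice}
Let $\cE$ be a finitely generated right $\Lambda$-module without $p$-torsion. It has a finite free resolution $\cF_\bullet$ with the following property. For all large $s$, the complex $\cF_\bullet\otimes_\Lambda D_s$ contains a subcomplex $\cF^\circ_\bullet$ of finite free $D_s^\circ$-modules such that
\begin{enumerate}[(i)]
\item $p\cF_\bullet^\circ\subset\cF_\bullet\otimes_\Lambda D_s^\circ\subset\cF_\bullet^\circ$;
\item $\cF^\circ_\bullet$ is a resolution of a module $\cE^\circ$ without $p$-torsion;
\item $\gamma$ is injective on $\cE^\circ/p^i$ for all $i\geq1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Filter $\Lambda/\pi_L$ and $\cE/\pi_L$ by the powers of the maximal ideal. The graded ring is a polynomial ring, so $\operatorname{gr}(\cE/\pi_L)$ has a finite graded free resolution. Lift it to a filtered free resolution of $\cE/\pi_L$. Since $\cE$ has no $p$-torsion, this lifts in turn to a free resolution $\cF_\bullet$ of $\cE$.

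Each basis vector $\epsilon$ of $\cF_\bullet$ has a degree $\deg\epsilon\geq0$. Let $a\in\Lambda$ be the coefficient of $\epsilon'$ in the differential of $\epsilon$, and let $l=\deg\epsilon-\deg\epsilon'$. Expand $a$ in the $h_i-1$ and the $u_i$. The terms of degree less than $l$ are divisible by $\pi_L$. The terms of degree $l$ reduce to the corresponding entry of the graded resolution.

Take $s$ so large that $|\pi_L|<r_s^{\deg\epsilon}$ for all $\epsilon$, and let $\cF^\circ_\bullet$ be spanned by the $\varpi_s^{-\deg\epsilon}\epsilon$. Then (i) holds. The new matrix entries $\varpi_s^{-l}a$ lie in $D_s^\circ$, and $\cF_\bullet^\circ/\pi_s$ is the graded resolution tensored with $k_s$. Nakayama's lemma gives (ii), and shows that $\cE^\circ/\pi_s$ is a graded module. The element $X_1^{p^s}-1$ is injective on any graded module, as one sees on the component of lowest degree. This gives (iii).
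\end{proof}

\subsection{The relations}

\begin{defin}
A finitely generated right $\Lambda$-module $\cE$ \emph{has an infinitesimal character} if for every $z\in Z(\fg)$ there is $f_z\in\cO_L[[u_1,\dots,u_g]][1/p]$ such that $z-f_z$ annihilates $\cE\otimes_\Lambda D_s$ for all $s$.
\end{defin}

Each invariant polynomial $P$ gives one relation on such a module. The key point is that modulo $\gamma$ it gives $\deg P$ relations.

\begin{prop}\label{prop:key}
Let $\cE$ be as in Lemma \ref{lem:lattice} and assume that it has an infinitesimal character. For all large $s$, every $P_i(y_2,\dots,y_d)$ annihilates $\cE^\circ/(p^j,\gamma)$.
\end{prop}

\begin{proof}
Let $P\in\mathcal P$ have degree $q$ and put $\varepsilon=p^j$. Let $z\in Z(\fg)$ be the symmetrization of $p^{(k+j)q}P$. By \eqref{eq:MF},
\[ z=\sum_{i=1}^q\varepsilon^ix_1^{q-i}P_i(x_2,\dots,x_d)+(\text{terms of degree less than }q). \]
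Multiply $z-f_z$ by $(p^s/(\zeta_p-1))^q$. The lower order terms and $f_z$ do not depend on $s$. So for large $s$ they contribute an element of $p^{j'}D_s^\circ$. Put $G_0=0$ and
\[ G_i=\sum_{l=1}^i\varepsilon^ly_1^{i-l}P_l(y_2,\dots,y_d)\qquad(1\leq i\leq q). \]
We have just shown that $G_q$ annihilates $\cE^\circ/p^{j'}$.

The elements $\gamma$, $v$ and $y_i$ commute on $\cE^\circ/p^{j'}$. Consider the localization $\cE'=(\cE^\circ/p^{j'})[1/v]$. It is flat over $\cO_s/p^{j'}$. By Lemmas \ref{lem:symbols}(i) and \ref{lem:lattice}(iii), $y_1$ is injective on $\cE'/\varepsilon^{i+1}$ for $i\leq q$. As $y_1^{q-i}G_i\equiv G_q$ modulo $\varepsilon^{i+1}$, we obtain
\[ \cE'G_i\subset\varepsilon^{i+1}\cE'\qquad(0\leq i\leq q). \]
Now $\varepsilon^iP_i=G_i-y_1G_{i-1}$. Hence $\varepsilon^i\cE'P_i\subset\varepsilon^i(\varepsilon\cE'+\cE'y_1)$. By flatness, the kernel of $\varepsilon^i$ on $\cE'$ is contained in $\varepsilon\cE'$. So $P_i$ annihilates $\cE'/(\varepsilon,y_1)$. This module equals $\cE^\circ/(p^j,\gamma)$, because $v$ is a unit modulo $\gamma$.
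\end{proof}

\begin{cor}\label{cor:tor}
Let $\cE$ be as in Proposition \ref{prop:key}. For all large $s$, the $\cB$-modules $\Tor^\Lambda_i(\cE,\overline\cQ)$ are annihilated by $p^{c+1}y_l^c$ for every $l>\nu$.
\end{cor}

\begin{proof}
By Lemma \ref{lem:lattice}(i), multiplication by $p$ on $\cF_\bullet\otimes_\Lambda\overline\cQ$ factors through $\cF^\circ_\bullet\otimes_{D_s^\circ}\overline\cQ$. By Lemmas \ref{lem:symbols}(iv) and \ref{lem:lattice}, the latter complex is quasi-isomorphic to
\[ \Kos\bigl(y_2,\dots,y_\nu;\ \cE^\circ/(p^j,\gamma)\bigr). \]
Its homology is annihilated by $y_2,\dots,y_\nu$ and by all the $P_i(y_2,\dots,y_d)$. We conclude by Corollary \ref{cor:null}.
\end{proof}

\section{Sheaves of overconvergent forms of infinite slope}\label{sec:sheaves}

\subsection{Construction}\label{sec:construction}

Let $\Pi$ be an admissible unitary $L$-Banach representation of $G$ with unit ball $\Pi^\circ$. We regard $\cM=\Hom_{\cO_L}(\Pi^\circ,\cO_L)$ as a right module over Iwasawa algebras. Let $\TT$ be a quotient of $\cO_L[[\tau_1,\dots,\tau_g]]$ which acts continuously on $\cM$ and commutes with $G$. Then $\fX=(\Spf\TT)^{\rm rig}$ is closed in the open unit polydisc $\mathbb U^g$. The $\tau_i$ act with spectral radius less than $1$ on each Banach completion $\cM\otimes D_r(H,L)$. So $\cO(\fX)$ acts on these completions and on $\Pi^{\la}$.

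\begin{hypothese}\label{hyp}
\begin{enumerate}[(i)]
\item The module $\cM$ is finite free over $\cO_L[[K]]$ for some open pro-$p$ subgroup $K\subset G$.
\item The algebra $Z(\fg)$ acts on $\Pi^{\la}$ through a homomorphism $\omega:Z(\fg)\to\cO(\fX)$.
\item The algebra $\TT[1/p]$ acts semisimply on the locally algebraic vectors of $\Pi$.
\end{enumerate}
\end{hypothese}

We assume this from now on. Fix $a\in L$ with $0<|a|<1$. Take $H\subset K$ as in section \ref{sec:H}. The equations $\tau_i=au_i$ identify $\Sp R_s$ with the closed polydisc of radius $|a|r_s$ in $\mathbb U^g_{L_s}$. Let $\fX_s$ be its intersection with $\fX_{L_s}$, and let $\widetilde\fX_s=\fX_s\times_{\Spec Z(\fg)}\ft^*$. Any given quasi-compact subset of $\fX$ lies in $\fX_s$ for all large $s$, provided that $|a|$ is close enough to $1$. This can be arranged by enlarging $L$.

Put $\cM_s=\cM\otimes_{\cO_L[[H]]}A_s$. Its continuous dual $\Pi_s\subset\Pi^{\la}\otimes L_s$ consists of the vectors satisfying the growth condition in \eqref{eq:def}. We define $S^\dagger_{\kappa,s}$ and $S^{\cl}_{\kappa,s}$ as in the introduction.

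Let $V$ be a finitely generated $\fg$-module over $L_s$ on which $\fn$ acts locally nilpotently. The element $h$ acts on $V$ by $\exp(p^sx_1)$. It acts on the Banach space $\cM_s\otimes_{U(\fg)}V$ by $m\otimes f\mapsto mh\otimes h^{-1}f$, and $h^p$ acts trivially there by Lemma \ref{lem:U}. We define
\begin{gather*}
J(V)=(\cM_s\otimes_{U(\fg)}V)/(h-\zeta_p),\\
\cK(V)=\Kos\bigl(\tau_1-au_1,\dots,\tau_g-au_g;\ J(V)\widehat\otimes R_s\bigr),\qquad\cW(V)=H_0(\cK(V)).
\end{gather*}
The space $J(V)$ is a direct summand of $\cM_s\otimes_{U(\fg)}V$. By Lemma \ref{lem:U}, the functors $J$ and $\cK$ are therefore exact, and $\cW$ is right exact.

For $f\in\cO(\mathbb U^g)$, the difference $f(\tau)-f(\tau')$ lies in the ideal of $\cO(\mathbb U^g\times\mathbb U^g)$ generated by the $\tau_i-\tau'_i$. Hence
\begin{equation}\label{eq:homotopy}
f(\tau)\text{ and }f(au)\text{ are homotopic on Koszul complexes of the sequence }\tau-au.
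\end{equation}
In particular the homology of $\cK(V)$ consists of $\cO(\fX_s)$-modules.

For the universal Verma module $V=U(\fg)/U(\fg)\fn$ we simply write $\cK$ and $\cW$. The right action of $\ft$ on $V$ and Hypothesis \ref{hyp}(ii) make $\cW$ an $\cO(\widetilde\fX_s)$-module.

\subsection{Coherence}

\begin{theor}\label{thm:coherence}
There is an integer $j_0$ such that the following holds for every $j\geq j_0$, every $k$ as above and all large $s$.
\begin{enumerate}[1)]
\item The $R_s$-modules $H_i(\cK)$ are finitely generated.
\item Let $x\in\fX_s$ satisfy $\dim_x\fX\leq b$. Then $H_i(\cK)_x=0$ for $i>0$, and $\cW_x$ is zero or Cohen--Macaulay of dimension $b$.
\end{enumerate}
\end{theor}

\begin{proof}
Let $C=\Kos(\tau_1-au_1,\dots,\tau_g-au_g;\cM[[u_1,\dots,u_g]])$. This complex does not depend on $H$. For each $H\subset K$ it is a complex of finite free $\Lambda$-modules in degrees $0,\dots,g$. Choose $c_0$ such that $p^{c_0}$ annihilates the $p$-power torsion of its homology. Put
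\[ c_1=(g+1)^2(c_0+c+1),\qquad j_0=bc_1+1. \]
These constants do not depend on $j$, $k$ or $s$. Fix $j\geq j_0$ and $k$.

Let $\cK^\circ=C\otimes_\Lambda\cQ^\circ$, so that $\cK=\cK^\circ[1/p]$. By Lemma \ref{lem:symbols}, the terms of $\cK^\circ$ are $p$-adic completions of free $R_s^\circ$-modules, and $\overline\cK=\cK^\circ/p^j$ is a complex of finite free $\cB$-modules.

\emph{Step 1: for large $s$ and $l>\nu$, the product of $p^{c_1}$ and a power of $y_l$ is null-homotopic on $\overline\cK$.}

For $z\in Z(\fg)$, lift $\omega(z)$ to $\widetilde\omega_z\in\cO(\mathbb U^g)$ and put $f_z=\widetilde\omega_z(au)$. This series has bounded coefficients because $|a|<1$. By Hypothesis \ref{hyp}(ii) and \eqref{eq:homotopy}, the element $z-f_z$ annihilates $H_i(C\otimes_\Lambda D_s)=H_i(C)\otimes_\Lambda D_s$. So Corollary \ref{cor:tor} applies to the quotient of $H_i(C)$ by its $p$-power torsion.

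Put $\alpha=p^{c_0+c+1}y_l^c$. For large $s$ it follows that $\alpha$ annihilates all the $\Tor^\Lambda_*(H_i(C),\overline\cQ)$. By the spectral sequence for $C\otimes_\Lambda\overline\cQ$, the element $\alpha^{g+1}$ annihilates the homology of $\overline\cK$. Since $\overline\cK$ is a complex of free modules in degrees $0,\dots,g$, the element $\alpha^{(g+1)^2}$ is null-homotopic on it.

\emph{Step 2: finiteness.}

The module $p^{c_1}H_i(\overline\cK)$ is finitely generated over $\cB$ and is annihilated by a power of each $y_l$. So it is finitely generated over the noetherian ring $R_s^\circ$. Moreover $H_i(\cK^\circ)/p^j$ embeds in $H_i(\overline\cK)$. Hence there are cycles $z_1,\dots,z_t$ of $\cK^\circ$ in degree $i$ such that every cycle $z$ of degree $i$ satisfies
\[ p^{c_1}z=\sum_la_lz_l+\partial w+p^{j-c_1}\,p^{c_1}z' \]
with $a_l\in R_s^\circ$, a chain $w$ and a cycle $z'$. Apply this to $z'$ and iterate. The process converges because $j>c_1$. So the $z_l$ generate $H_i(\cK)$, which proves 1).

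\emph{Step 3: for every point $x$ of $\Sp R_s$ we have $H_i(\cK\otimes_{R_s}k(x))=0$ when $i>g-b$.}

Let $\cO'$ be the ring of integers of $k(x)$. Put $\cB'=\cB\otimes_{R_s^\circ}\cO'$ and $\overline\cK{}'=\overline\cK\otimes_{R_s^\circ}\cO'$. As $\cB'$ is a polynomial ring in $b$ variables, there is an exact \v Cech complex
\[ 0\to\cB'\to\bigoplus_l\cB'[y_l^{-1}]\to\cdots\to\cB'[(y_{\nu+1}\cdots y_d)^{-1}]\to\mathcal H\to0, \]
with $b$ terms between $\cB'$ and $\mathcal H$. Tensor it with $\overline\cK{}'$. The homotopies of Step 1 survive base change. So $p^{c_1}$ annihilates the homology of each of the $b$ middle complexes. If $i+b>g$, then $H_{i+b}(\overline\cK{}'\otimes\mathcal H)=0$ for reasons of degree. The long exact sequences then show that $p^{bc_1}$ annihilates $H_i(\overline\cK{}')$.

Since $j>bc_1$, we can apply the iteration of Step 2 to $\cK^\circ\otimes_{R_s^\circ}\cO'$, with exponent $bc_1$ and an empty family of cycles. This gives the claim.

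\emph{Step 4: conclusion.}

The complex $\cK$ is a bounded complex of flat $R_s$-modules with finitely generated homology. By Step 3, its localization at $x$ is quasi-isomorphic to a complex of finite free modules in degrees $0,\dots,g-b$. The local ring of $R_s$ at $x$ is regular of dimension $g$. If $\dim_x\fX\leq b$, the homology is supported in codimension at least $g-b$. By the acyclicity lemma \cite{PS}, the complex is then a resolution of $\cW_x$. The Auslander--Buchsbaum formula shows that $\cW_x$, if non-zero, has depth at least $b$. This proves 2).
\end{proof}

We now fix $j$, $k$ and $s$ as in the theorem, and view $\cW$ as a coherent sheaf on $\widetilde\fX_s$ or on $\fX_s$. If $V$ is a highest weight module, then $\cW(V)$ is a quotient of $\cW$ and hence is coherent.

A continuous map of Banach modules over an affinoid algebra has closed image if its cokernel is finitely generated. So the map $J(V)\to\cW(V)$ is continuous, and the fibers of $\cW(V)$ are Hausdorff quotients of $J(V)$. The dual of $J(V)$ is the $\zeta_p$-eigenspace of $h$ in $\Hom_\fg(V,\Pi_s)$. After a finite extension of scalars we therefore have
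\begin{equation}\label{eq:fiber}
\cW\otimes k(x,\kappa)=\cW(M(\kappa))\otimes k(x)=S^\dagger_{\kappa,s}[\fm_x]',\qquad
\cW(L(\lambda))\otimes k(x)=S^{\cl}_{\lambda,s}[\fm_x]'
\end{equation}
for $(x,\kappa)\in\widetilde\fX_s$ and $\lambda$ dominant algebraic.

\subsection{Dimension of supports}

\begin{prop}\label{prop:support}
Let $V$ be a highest weight module of Gelfand--Kirillov dimension $\delta$. Then the support of $\cW(V)$ has dimension at most $\delta$.
\end{prop}

\begin{proof}
Let $Y$ be an irreducible component of the support, with its reduced structure. Suppose that $e=\dim Y>\delta$. Choose a non-zero $R_s$-linear map $\cW(V)\to\cO(Y)$ and a highest weight generator $f_0$ of $V$. Composing with $m\mapsto m\otimes f_0$, we obtain a non-zero continuous $\cO_s[\tau]$-linear map
\[ \iota:\cM_s\longrightarrow\cO(Y). \]
Rescale it so that it sends $\cM\otimes A_s^\circ$ into the unit ball $\cO(Y)^\circ$ for the supremum norm. The span of $\cM$ is dense in $\cM_s$, so there is $m\in\cM$ with $\phi=\iota(m)\neq0$.

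Let $m_1,\dots,m_t$ generate $\cM$ over $\cO_L[[H^{p^{s+1}}]]$. By Lemma \ref{lem:U},
\[ \iota(\cM\otimes\cO_s)\subset\sum_l\iota(m_lU^\circ_{\leq i})+p^i\cO(Y)^\circ . \]
Each $\iota(m_lU^\circ_{\leq i})$ is a quotient of $U^\circ_{\leq i}f_0$, which is a free $\cO_s$-module of rank $O(i^\delta)$. So there is a constant $C_0$ such that, for all $i\geq1$, the image of $\cM\otimes\cO_s$ in $\cO(Y)^\circ/p^i$ is generated by at most $C_0i^\delta$ elements. The same then holds for all its submodules.

Choose a smooth point of $Y$ at which $\phi$ does not vanish. After renumbering, $\tau_1,\dots,\tau_e$ are local coordinates there. Over a finite extension, they identify a neighborhood of this point, on which $|\phi|$ is constant, with a closed polydisc inside the unit polydisc. Hence there is $C_1>0$ with the following property. If $f\in\cO_s[\tau_1,\dots,\tau_e]$ has Gauss norm $1$ and degree less than $q$ in each variable, then
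\begin{equation}\label{eq:lower}
|f\phi|_{\sup}\geq p^{-C_1q}.
\end{equation}

The polynomials of degree less than $q$ in each variable form a free $\cO_s$-module of rank $q^e$. Consider the map $f\mapsto f\phi=\iota(fm)$ modulo $p^i$. Let $q$ be the smallest integer with $q^e>C_0i^\delta$. The image needs fewer than $q^e$ generators, so the kernel contains a polynomial of Gauss norm $1$. By \eqref{eq:lower} we get $i\leq C_1q=O(i^{\delta/e})$. This is false for large $i$.
\end{proof}

\section{Multiplicities at classical points}\label{sec:main}

We keep Hypothesis \ref{hyp}. Let $\lambda$ be a dominant algebraic weight.

\begin{defin}
A point $x\in\fX(L)$ is a \emph{generic classical point of weight $\lambda$} if the smooth representation $\Hom_\fg(L(\lambda),\Pi^{\la})[\fm_x]\otimes\overline\QQ_p$ contains an irreducible generic subrepresentation $\pi$.
\end{defin}

\subsection{Classical forms of infinite slope}

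Let $x$ be such a point and identify $\overline\QQ_p$ with $\mathbb C$. Let $\psi$ be a character of $\QQ_p$ with kernel $p\ZZ_p$ and $\psi(1)=\zeta_p$. By Harish-Chandra \cite{HC}, the character of $\pi$ near $1$ is a linear combination $\sum c_{\mathbb O}\widehat\mu_{\mathbb O}$ of the Fourier transforms, with respect to $\psi$, of the invariant measures on the nilpotent orbits $\mathbb O\subset\fg^*$. For regular $\mathbb O$ the coefficient $c_{\mathbb O}$ is, up to a positive normalization, the dimension of the corresponding space of Whittaker functionals \cite{Rod,MW,Var}. So $c_{\mathbb O}\geq0$ for all regular orbits, and $c_{\mathbb O}>0$ for at least one of them.

We choose the element $\xi$ of section \ref{sec:coord} in a regular orbit with $c_{\mathbb O}>0$. We choose $a$ such that $|\tau_i(x)|<|a|$ for all $i$.

\begin{prop}\label{prop:classical}
Let $j$ be large, and then let $k$ be large with $k+j$ even. Then $S^{\cl}_{\lambda,s}[\fm_x]\neq0$ for all large even $s$.
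\end{prop}

\begin{proof}
The formula $\exp(X)\mapsto\psi(p^{-s-k-j}\xi(X))$ defines a character $\psi_s$ of $H^{p^s}/H^{p^{s+1}}$ with $\psi_s(h)=\zeta_p$. For large $s$ the character expansion is valid on $H^{p^s}$. By Fourier inversion, the multiplicity of $\psi_s$ in $\pi$ is then
\[ \sum_{\mathbb O}c_{\mathbb O}\,\mu_{\mathbb O}(p^{-s-k-j}\Omega),\qquad
\Omega=\{\eta\in\fg^*\mid\eta(e_1)\in1+p\ZZ_p,\ \eta(e_i)\in p^{j+1}\ZZ_p\text{ for }i\geq2\}. \]
The non-regular nilpotent elements form a closed cone which does not contain $\xi$. For large $j$ this cone does not meet $\Omega$, so all terms of the sum are non-negative. Nilpotent orbits are stable under multiplication by squares, and $\Omega$ is an open neighborhood of $\xi$. So the term of the orbit of $\xi$ is positive.

Let $f\in\pi\otimes L(\lambda)$ be the product of a non-zero $\psi_s$-eigenvector and a highest weight vector. It is classical of weight $\lambda$, and $hf=\zeta_pf$. For large $k$, the group $H$ acts trivially modulo $p$ on a lattice in $L(\lambda)$. On $\pi^{H^{p^{s+1}}}$, each $h_i$ is diagonalizable with eigenvalues in $\mu_{p^{s+1}}$. Hence each $(h_i-1)/\varpi_s$ is power-bounded on the finite dimensional space $\pi^{H^{p^{s+1}}}\otimes L(\lambda)$. So $f$ satisfies the growth condition in \eqref{eq:def}, and $S^{\cl}_{\lambda,s}[\fm_x]\otimes_{L_s}\overline\QQ_p\neq0$.
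\end{proof}

\subsection{The BGG resolution}

We fix $j$, $k$ and $s$ such that $x\in\fX_s$ and such that Theorem \ref{thm:coherence} and Proposition \ref{prop:classical} both apply. Put $m^{\cl}=\dim S^{\cl}_{\lambda,s}[\fm_x]>0$. Let $\Delta$ be the set of absolute simple roots.

\begin{theor}\label{thm:main}
Let $x$ be a generic classical point of weight $\lambda$. Assume that the tangent space of $\fX$ at $x$ has dimension at most $b$.
\begin{enumerate}[1)]
\item The space $\fX$ is smooth of dimension $b$ at $x$. The sheaf $\cW$ is free near each of the points $(x,w\cdot\lambda)$, of a rank $m^\dagger$ which does not depend on $w\in W$.
\item We have
\[ |W|\,m^\dagger\geq2^\nu m^{\cl}\qquad\text{and}\qquad(|\Delta|-1)\,m^\dagger\geq(\nu-1)\,m^{\cl}. \]
\end{enumerate}
In particular $S^\dagger_{\lambda,s}[\fm_x]$ contains non-classical forms if some absolute simple factor of $\underline G$ is not of type $A_1$.
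\end{theor}

\begin{proof}
\emph{Step 1: the local structure of $\cW$.}

By \eqref{eq:fiber} we have $\cW_x\neq0$. By Theorem \ref{thm:coherence}, $\cW_x$ is Cohen--Macaulay of dimension $b$. The assumption on the tangent space then shows that the local ring $\cO_x$ of $\fX_s$ is regular of dimension $b$. Hence $\cW_x$ is free over it.

The map $\ft^*\to\Spec Z(\fg)$ is the quotient by the dot action, and $\lambda$ has trivial stabilizer. So on a small affinoid neighborhood $\mathcal U$ of $x$ there is a map $\kappa:\mathcal U\to\ft^*$ with $\kappa(x)=\lambda$, such that the preimage of $\mathcal U$ in $\widetilde\fX_s$ is the disjoint union of the graphs of the $w\cdot\kappa$. After shrinking $\mathcal U$ we get
\[ \cW|_{\mathcal U}=\bigoplus_{w\in W}\cW_w, \]
where $\cW_w$ is free of some rank $m_w\geq0$ and $\ft$ acts on it by $w\cdot\kappa$. We have $m_1\geq m^{\cl}>0$.

Let $\overline\cO$ be the quotient of $\cO_x$ by the $\dim\ft$ coordinates of $\kappa-\lambda$. Then $\cW(M(w\cdot\lambda))_x=\overline\cO{}^{m_w}$. Verma modules have Gelfand--Kirillov dimension $\nu$. So Proposition \ref{prop:support} gives $\dim\overline\cO\leq\nu=b-\dim\ft$. The coordinates of $\kappa-\lambda$ therefore form a regular sequence, and $\dim\overline\cO=\nu$.

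\emph{Step 2: a free resolution of the residue field.}

The module $M(w\cdot\lambda)$ is resolved by a Koszul complex for the right action of $\ft$ on $U(\fg)/U(\fg)\fn$. Apply the exact functor $\cK$. By Theorem \ref{thm:coherence} and Step 1, the complex $\cK(M(w\cdot\lambda))_x$ has homology only in degree $0$.

The space $J(L(\lambda))$ is finite dimensional, since $A_s$ is finite over the closure of $U(\fg)$. So $\cK(L(\lambda))$ also has homology only in degree $0$. By Hypothesis \ref{hyp}(iii) and \eqref{eq:fiber}, we have $\cW(L(\lambda))_x=k(x)^{m^{\cl}}$.

The BGG resolution of $L(\lambda)$ has the term $\bigoplus_{\lg(w)=i}M(w\cdot\lambda)$ in degree $i$, where $\lg$ is the length \cite[Ch.~6]{Hum}. It therefore yields an exact sequence
\begin{equation}\label{eq:BGG}
0\to\overline\cO{}^{m_{w_0}}\to\cdots\to\bigoplus_{\lg(w)=1}\overline\cO{}^{m_w}\to\overline\cO{}^{m_1}\to k(x)^{m^{\cl}}\to0 .
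\end{equation}
The residue field of $\overline\cO$ thus has finite projective dimension, and $\overline\cO$ is regular. So $\kappa$ is smooth at $x$. We shrink $\mathcal U$ so that $\kappa$ is smooth on $\mathcal U$.

\emph{Step 3: the ranks $m_w$ are equal.}

We use the fact that $w\cdot\lambda$ is a $p$-adic limit of dominant weights. Let $w,w'\in W$. For large $i$ the weight $\mu=w\cdot\lambda+2p^i\delta_G$ is dominant, and $w^{-1}\cdot\mu$ is close to $\lambda$. Since $\kappa$ is smooth, there is then a point $x'\in\mathcal U(L_s)$ with $w\cdot\kappa(x')=\mu$. Let $\overline\cO{}'$ be the local ring at $x'$ of the fiber of $\kappa$. It is regular of dimension $\nu$.

As $\mu$ is dominant, there is an embedding $M(w'\cdot\mu)\subset M(\mu)$. Its cokernel $V$ has Gelfand--Kirillov dimension less than $\nu$. Right exactness of $\cW$ gives an exact sequence
\[ (\overline\cO{}')^{m_{w'w}}\longrightarrow(\overline\cO{}')^{m_w}\longrightarrow\cW(V)_{x'}\longrightarrow0 . \]
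By Proposition \ref{prop:support} the last term is a torsion module. Hence $m_{w'w}\geq m_w$. As $w$ and $w'$ are arbitrary, this proves 1).

\emph{Step 4: Betti numbers.}

The minimal free resolution of $k(x)^{m^{\cl}}$ over $\overline\cO$ is a sum of Koszul complexes, and has rank $\binom\nu i m^{\cl}$ in degree $i$. The resolution \eqref{eq:BGG} is the direct sum of the minimal one and a split exact complex. Comparing total ranks gives the first inequality.

The split complex has rank $m^\dagger-m^{\cl}$ in degree $0$, and hence at least that rank in degree $1$. So
\[ |\Delta|\,m^\dagger\geq\nu\,m^{\cl}+(m^\dagger-m^{\cl}), \]
which is the second inequality. If some simple factor is not of type $A_1$, then $\nu>|\Delta|\geq2$, and so $m^\dagger>m^{\cl}$.
\end{proof}

\begin{cor}\label{cor:constant}
Let $Y$ be the irreducible component of $\fX_s$ through $x$, and let $(x',\kappa)\in\widetilde\fX_s$ lie above $Y$. Then $\dim S^\dagger_{\kappa,s}[\fm_{x'}]\geq m^\dagger$. Equality holds if $\fX$ is smooth at $x'$ and $\kappa$ has trivial stabilizer for the dot action.
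\end{cor}

\begin{proof}
The preimage of $Y$ is finite and flat over $Y$. So each of its irreducible components passes through one of the points $(x,w\cdot\lambda)$, and $\cW$ has generic rank $m^\dagger$ on it. The inequality follows from semicontinuity and \eqref{eq:fiber}. Under the extra assumptions $\widetilde\fX_s$ is smooth of dimension $b$ at $(x',\kappa)$, so $\cW$ is free there by Theorem \ref{thm:coherence}.
\end{proof}

\section{Definite unitary groups}\label{sec:unitary}

We return to the notation of the introduction and replace $\Pi$ by its direct summand on which $\TT$ acts. Here
\[ \nu=[F:\QQ]\binom n2,\qquad|W|=(n!)^{[F:\QQ]},\qquad|\Delta|=[F:\QQ](n-1). \]

\subsection{Verification of the hypotheses}

We use the following standard facts. An automorphic representation of $U$ has a base change to $\GL_n$ over $E$, which is compatible with the local components at split places \cite{Lab,Shi}. It has a conjugate self-dual Galois representation (up to a fixed twist), which is de Rham with Hodge--Tate weights determined by its weight. These representations interpolate to a determinant \cite{Che} of $\Gal_E$ with values in $\TT$, whose values generate $\TT$ topologically. In particular $\TT$ is noetherian.

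\begin{lemma}\label{lem:hypok}
The pair $(\Pi,\TT)$ satisfies Hypothesis \ref{hyp}.
\end{lemma}

\begin{proof}
A torsion-free open pro-$p$ subgroup $K\subset G$ acts freely on $U(\QQ)\backslash U(\mathbb A^\infty)/K^p$, with finitely many orbits. This gives (i). Part (iii) is the semisimplicity of spaces of classical automorphic forms.

Part (ii) is due to \cite{DPS,PQ}, and we recall the argument. By \cite[Thm.~1.1]{PQ}, the Sen polynomials of a family of determinants are analytic on the base. After the usual shift by a half sum of roots they define $\omega:Z(\fg)\to\cO(\fX)$. By (iii) and the formula for the Hodge--Tate weights, $z-\omega(z)$ annihilates the locally algebraic vectors. These are dense in $\Pi^{\la}$ by (i), because polynomial functions are dense in $\mathcal C^{\la}(K,L)$.
\end{proof}

\begin{lemma}\label{lem:tangent}
Let $\lambda$ and $\chi$ be as in Theorem \ref{thm:intro1}. Then $\chi$ defines a generic classical point $x$ of weight $\lambda$, and the tangent space of $\fX$ at $x$ has dimension at most $b$.
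\end{lemma}

\begin{proof}
Write $\rho=\rho_\chi$. Since $\rho$ is irreducible, the base change of an automorphic representation with eigensystem $\chi$ is cuspidal. Its local components are therefore generic, which gives the first assertion.

A tangent vector at $x$ defines a conjugate self-dual deformation of $\rho$ to the dual numbers, and is determined by it. So the tangent space embeds in $H^1(\Gal_{F,S},\ad\rho)$, where $\ad\rho$ is extended to $\Gal_F$ in the usual way. Thorne \cite{Tho} proves that $H^1_f(F,\ad\rho)=0$ for the Galois representation $\rho$ of any regular algebraic polarizable cuspidal representation, provided that $\rho$ is irreducible on $\Gal_{E(\zeta_{p^\infty})}$. So the tangent space embeds in
\[ \bigoplus_{v\in S}H^1(F_v,\ad\rho)/H^1_f(F_v,\ad\rho). \]
Genericity and local-global compatibility \cite{Car} give $H^0(F_v,\ad\rho(1))=0$ for all finite $v$, see \cite[\S1]{All}. Now apply local duality and the local Euler characteristic formula. The terms with $v\nmid p$ vanish. For $v\mid p$ the Hodge--Tate weights are regular, so the term at $v$ has dimension $[F_v:\QQ_p]\bigl(n^2-\binom n2\bigr)$. These dimensions add up to $b$.
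\end{proof}

\subsection{Proofs of the main theorems}

Theorem \ref{thm:intro3} follows from Lemma \ref{lem:hypok}, Theorem \ref{thm:coherence} and \eqref{eq:fiber}. Theorem \ref{thm:intro2} follows from Lemma \ref{lem:tangent}, Theorem \ref{thm:main} and \eqref{eq:fiber}. For $n=3$ and $F=\QQ$ we use the second inequality of Theorem \ref{thm:main}, with $\nu=3$ and $|\Delta|=2$.

\begin{proof}[Proof of Theorem \ref{thm:intro1}]
By Theorem \ref{thm:main} there is a non-classical form $f\in S^\dagger_{\lambda,s}[\chi]$. It remains to deal with the Hecke operators at $p$. Let $N_0\subset N$ be a principal congruence subgroup fixing $f$. The Atkin--Lehner ring $\ZZ[T^+]$ acts on $N_0$-invariant forms by $[t]=t\circ\mathrm{Av}_{t^{-1}N_0t}$, where $\mathrm{Av}$ denotes averaging. The monoid $T^+$ is generated by the maximal compact subgroup $T_0$, the center $Z$ of $G$, and the elements $t_{v,i}$ for $v\mid p$ and $1\leq i<n$. Here $t_{v,i}$ has a uniformizer of $F_v$ in its first $i$ diagonal entries and $1$ elsewhere.

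We may choose $\xi$ to be non-zero on the center of each factor $\fn_v$ of $\fn$, as this is a dense open condition. Take $e_v$ in that center with $\xi(e_v)=1$. For large $j$ we have $p^{k+j}e_v\in x_1+p(\cL\cap\fn)$. By Lemma \ref{lem:U}, the element $\exp(p^{s+k+j}e_v)$ then acts on $f$ by $\zeta_p$. It lies in $t_{v,i}^{-l}N_0t_{v,i}^l$ for large $l$. Hence $[t_{v,i}]^lf=0$.

A cocompact subgroup of $Z$, coming from the global center, acts trivially on $\Pi$. Moreover $B$ acts on $S^\dagger_\lambda(K^p)$ by a smooth representation twisted by $\lambda$. So $f$ generates a finite dimensional module over the Atkin--Lehner ring. After enlarging $L$, the quotient
\[ S^\dagger_\lambda(K^p)[\chi]\,/\,S^{\cl}_\lambda(K^p)[\chi] \]
therefore contains a non-zero $N_0$-invariant eigenvector $\overline f$ of $ZT_0$ which is annihilated by all the $[t_{v,i}]$.

The subgroup of $B$ generated by $ZT_0$ and the groups $t_{v,i}^{-1}N_0t_{v,i}$ is compact modulo $Z$. By the two facts just used, it acts semisimply on $S^\dagger_\lambda(K^p)[\chi]$. Lift $\overline f$ by a section which is equivariant for this subgroup. The lift is non-classical, $N_0$-invariant and an eigenvector of $ZT_0$. Its average over each $t_{v,i}^{-1}N_0t_{v,i}$ vanishes, so it is annihilated by all the $[t_{v,i}]$.
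\end{proof}

\end{document}
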